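\documentclass[12pt]{amsart}
\usepackage{fullpage,url,amssymb,enumerate,colonequals}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qbar}{{\overline{\Q}}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calX}{\mathcal{X}}
\DeclareMathOperator{\Char}{char}
\DeclareMathOperator{\End}{End}
\newcommand{\isom}{\simeq}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\usepackage{microtype}
\usepackage{hyperref}

\begin{document}

\title{The rationality problem for smooth Fano varieties is undecidable}
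\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a one-parameter family of smooth Fano varieties for which no algorithm decides whether a given member over $\Qbar$ is rational. The same family works for stable rationality and retract rationality. We also prove that geometric rationality is undecidable for smooth Fano varieties defined over $\Q$, and for those defined over a suitable global function field of any odd characteristic.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety over an algebraically closed field. If $X$ is a curve, its genus determines whether it is rational. If $X$ is a surface, Castelnuovo's criterion does. Both tests can be carried out by an algorithm. For varieties of arbitrary dimension over $\Qbar$, the decidability of birational equivalence appears as an open problem in Poonen's survey \cite{Poo14}.

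The classical test cases for rationality are the smooth \emph{Fano} varieties, and here there are reasons to hope for a criterion. In characteristic $0$, those of a given dimension form finitely many families \cite{KMM92}. Within a family, the rational members are parametrized by a countable union of closed subvarieties \cite{KT19}. This union can be dense without being everything \cite{HPT18}, but for cubic fourfolds, for example, there is a precise conjecture describing it \cite{Kuz10}. So we ask: For each family of smooth Fano varieties, is there an algorithm, possibly depending on the family, that recognizes the rational members?

Our first theorem shows that there is not, because the rational members of a one-parameter family can record an arbitrary recursively enumerable set. (Terminology is fixed in Section~\ref{S:varieties}.) For $\lambda \ne 0,1$ in a field of characteristic not $2$, let $E_\lambda$ be the elliptic curve $y^2=x(x-1)(x-\lambda)$, and let $\End E_\lambda$ be its geometric endomorphism ring.

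\begin{theorem}
\label{T:family}
Let $A$ be a recursively enumerable set of primes. There exist a dense open subscheme $U \subseteq \Aff^1_\Q-\{0,1\}$ and a smooth projective morphism $\calX \to U$, whose fibers are Fano complete intersections in a product of two projective spaces, such that the following hold for $\lambda \in U(\CC)$.
\begin{enumerate}[\upshape (a)]
\item If $\End E_\lambda \isom \Z[\ell i]$ with $\ell \in A$, then $\calX_\lambda$ is rational.
\item If $\End E_\lambda \isom \Z[\ell i]$ for a prime $\ell \notin A \cup \{5\}$, or if $\lambda$ is transcendental, then $\calX_\lambda$ is not retract rational.
\end{enumerate}
\end{theorem}

\begin{corollary}
\label{C:undecidable}
For a suitable such family, no algorithm decides, given $\lambda \in U(\Qbar)$, whether the complex variety $\calX_\lambda$ is rational. The same is true with ``stably rational'' or ``retract rational'' in place of ``rational''.
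\end{corollary}

\begin{remark}
The fibers have Picard number $2$, by the Lefschetz theorem. Multiplying them by projective spaces shows that all three properties are undecidable for smooth Fano varieties of each sufficiently large dimension. We have not computed the dimension, and we do not know whether Picard number $1$ is possible.
\end{remark}

The parameters $\lambda$ used for Corollary~\ref{C:undecidable} have unbounded degree over $\Q$. Our second theorem fixes the field of definition instead of the family, and applies also in positive characteristic.

\begin{theorem}
\label{T:fields}
Let $k$ be an algebraically closed field of characteristic not $2$ that is not algebraic over a finite field. Then $k$ has a subfield $k_0$, equal to $\Q$ or to $\F(\tau)$ with $\F$ finite, for which there is an algorithm of the following kind. Its input is a finite system $\calP$ of polynomial equations over $\Z$. Its output is a smooth Fano complete intersection $X$ over $k_0$ in a product of two projective spaces such that
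\begin{enumerate}[\upshape (a)]
\item if $\calP$ has a solution in $\Z$, then $X_k$ is rational;
\item otherwise $X_k$ is not retract rational.
\end{enumerate}
\end{theorem}

Both proofs begin by converting $\calP$ into a system $q$ of quadratic forms over $k(t_1,t_2)$. This step is a projective version of the proof by Kim and Roush \cite{KR92} that Hilbert's tenth problem over $\CC(t_1,t_2)$ is undecidable. The use of endomorphisms of elliptic curves goes back to Denef \cite{Den78}, and the use of conics to compare them is due to Kim and Roush; see also \cite{Eis04}.

The main task is to attach to $q$ a smooth Fano variety whose rationality is governed by the zeros of $q$. We form a weighted sum of many copies of $q$, and regard its variables as the entries of a matrix. A zero of $q$ then produces a large linear space of zeros, all of rank $1$, and projection from that space proves rationality. Perturbing the equations by $2 \times 2$ minors preserves all these linear spaces at once, and this leaves enough freedom to make the variety smooth. In the other direction, if the reduction of $q$ at a valuation has no zero, then our choice of weights confines certain rational curves to a small neighborhood of a product of genus~$1$ curves.

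\begin{remark}
The last step belongs to the degeneration method of Voisin \cite{Voi15} and Colliot-Th\'el\`ene and Pirutka \cite{CTP16}, which was applied to quadric bundles in \cite{HPT18} and \cite{Sch19}. It is closest to the specialization of $R$-equivalence, which is used in \cite{CTP16} to disprove retract rationality, and to Koll\'ar's examples \cite{Kol04} of hypersurfaces with many $R$-equivalence classes. We give a direct argument with valuations, which needs no resolution of singularities.
\end{remark}

\section{Varieties}
\label{S:varieties}

Varieties are geometrically integral. A smooth projective variety is \defi{Fano} if its anticanonical bundle is ample. A variety $X$ is \defi{rational} if it is birational to a projective space, and \defi{stably rational} if some $X \times \PP^a$ is rational. It is \defi{retract rational} \cite{Sal84} if there are a dense open $X' \subseteq X$, an open $W$ in an affine space, and morphisms $\iota \colon X' \to W$ and $\pi \colon W \to X'$ with $\pi \iota$ equal to the identity. One may then replace $X'$ by any smaller dense open, and $W$ by its preimage. Each of the three properties implies the next.

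A \defi{Diophantine system} is a finite set of polynomial equations with coefficients in $\Z$.

\section{Systems of quadratic forms}
\label{S:systems}

Let $q=(q_1,\ldots,q_r)$ be a system of quadratic forms in $m$ variables over a field $K$. Call $q$ \defi{isotropic} if $q(x)=0$ for some nonzero $x \in K^m$, and \defi{anisotropic} otherwise. The first lemma is Springer's argument \cite{Spr55}, applied to systems.

\begin{lemma}
\label{L:Springer}
If $q$ is anisotropic over $K$, then the system $q(x)+z\,q(x')$ of $r$ forms in $2m$ variables is anisotropic over $K((z))$.
\end{lemma}

\begin{proof}
A nontrivial zero can be scaled to have coordinates in $K[[z]]$, not all divisible by $z$. Reducing modulo $z$ shows that $z$ divides $x$. Dividing the equations by $z$ and reducing again shows that $z$ divides $x'$, a contradiction.
\end{proof}

Now let $k$ be algebraically closed of characteristic not $2$, let $\lambda \in k-\{0,1\}$, and let $E=E_\lambda$. Let $K'=k(E \times E)$, and let $P_1,P_2 \in E(K')$ be the two projections. A rational map between abelian varieties is a translate of a homomorphism, so
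\[
	E(K') = (\End E) P_1 \oplus (\End E) P_2 \oplus E(k).
\]
We write $\equiv$ for congruence modulo $E(k)$. For points $P=(X:Y:Z)$ and $Q=(X':Y':Z')$ of $E(K')$, write $P \sim Q$ if
\begin{equation}
\label{E:conic}
	YZ' \xi_1^2 + ZY' \xi_2^2 = ZZ' \xi_3^2
\end{equation}
has a solution in $\PP^2(K')$. This is automatic if $P$ or $Q$ is in $E[2]$, since then a coefficient vanishes. Otherwise \eqref{E:conic} is the conic $y(P)\xi_1^2+y(Q)\xi_2^2=\xi_3^2$.

\begin{lemma}
\label{L:conic}
Let $\alpha,\beta,\gamma \in \End E$, and suppose that $P \equiv P_1+\alpha P_2$.
\begin{enumerate}[\upshape (a)]
\item We have $P \sim \beta P$.
\item If $Q \equiv \beta P_1+\gamma P_2$ and $P \sim Q$, then $\gamma=\beta\alpha$.
\end{enumerate}
Both statements remain true with $P_1$ and $P_2$ interchanged.
\end{lemma}

\begin{proof}
(a) If $\beta \ne 0$, the conic is defined over the subfield $k(x(P),y(P))$. This has transcendence degree $1$ over $k$, so Tsen's theorem applies.

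(b) The map $(P,P_2)$ is an automorphism of the variety $E \times E$. Thus the equation $P=(0,0)$ defines a prime divisor $\Gamma$, identified with $E$ by $P_2$, and $y(P)$ vanishes to order $1$ along $\Gamma$. We have $Q \equiv \beta P+\epsilon P_2$ with $\epsilon=\gamma-\beta\alpha$. Suppose that $\epsilon \ne 0$. Then $Q|_\Gamma$ is a translate of the isogeny $\epsilon$. Each zero of $y(Q)|_\Gamma$ has multiplicity equal to the inseparable degree of $\epsilon$, which is odd. So $y(Q)$ is a unit along $\Gamma$ with nonsquare residue. Therefore $\xi_3^2-y(Q)\xi_2^2$ is nonzero of even order along $\Gamma$ whenever $(\xi_2,\xi_3) \ne (0,0)$, and it cannot equal $y(P)\xi_1^2$. This contradicts $P \sim Q$.
\end{proof}

\begin{proposition}
\label{P:encoding}
From a Diophantine system $\calP$ one can compute a system $q$ of quadratic forms over $\Z[\lambda,t_1,t_2]$, in at least $5$ variables, with the following property. Let $k$ be algebraically closed of characteristic not $2$, and specialize $\lambda$ to an element of $k-\{0,1\}$ for which $\End E_\lambda$ is commutative. Then $q$ is isotropic over $k(t_1,t_2)$ if and only if $\calP$ has a solution in $\End E_\lambda$.
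\end{proposition}

\begin{proof}
After adding unknowns, we may assume that each equation of $\calP$ has one of the forms $x_a=1$, $x_a+x_b=x_c$, and $x_ax_b=x_c$. For each unknown $x_a$, introduce unknown points $A_a,B_a \in E(K')$ subject to
\begin{equation}
\label{E:variables}
	P_1 \sim A_a, \qquad P_2 \sim B_a, \qquad P_1+P_2 \sim A_a+B_a.
\end{equation}
Translate the three kinds of equations into the respective conditions
\begin{equation}
\label{E:equations}
	A_a=P_1, \qquad A_a+A_b=A_c, \qquad P_1+B_b \sim A_a+B_c.
\end{equation}
If $(x_a)$ solves $\calP$ in $\End E$, then the points $A_a=x_aP_1$ and $B_a=x_aP_2$ satisfy all these conditions, by Lemma~\ref{L:conic}(a). Conversely, by Lemma~\ref{L:conic}(b), the conditions \eqref{E:variables} force $A_a \equiv x_aP_1$ and $B_a \equiv x_aP_2$ for some $x_a \in \End E$, and then \eqref{E:equations} forces $(x_a)$ to solve $\calP$.

It remains to express the conditions by quadratic forms, independently of $k$. Let
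\[
	R \colonequals \Z\left[\lambda,\frac{1}{2\lambda(\lambda-1)}\right], \qquad
	R' \colonequals \frac{R[t_1,t_2,u_1,u_2]}{\bigl(u_j^2-t_j(t_j-1)(t_j-\lambda) : j=1,2\bigr)},
\]
so that $P_j=(t_j,u_j)$. Fix multihomogeneous equations for the graph of addition on the elliptic curve $E_\lambda$ over $R$. Use one copy of $\PP^2$ for each unknown point, one for each sum of points that appears above, and one for each instance of \eqref{E:conic}. Our conditions then define a closed subscheme $V$ of a power of $\PP^2_{R'}$, and we have shown that $V(K') \ne \emptyset$ if and only if $\calP$ has a solution in $\End E$.

After a Segre embedding and a Veronese embedding, $V$ is cut out in some $\PP^{m'-1}_{R'}$, with $m' \ge 2$, by quadratic and linear forms. Replacing the linear forms by their squares does not change the points over fields. Now expand each variable and each form in the basis $1,u_1,u_2,u_1u_2$ of $R'$ over $R[t_1,t_2]$, which is also a basis of $K'$ over $k(t_1,t_2)$. This gives a system of quadratic forms in $4m'$ variables over $R[t_1,t_2]$ that is isotropic over $k(t_1,t_2)$ exactly when $V(K') \ne \emptyset$. Finally, multiply by a power of $2\lambda(\lambda-1)$ to clear denominators.
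\end{proof}

\section{Rational integers in quadratic orders}

Denef \cite{Den75} gave Diophantine definitions of $\Z$ in quadratic rings. We need one definition that works for all imaginary quadratic orders, so we include a version of his Pell equation argument; compare also \cite{MS20}.

\begin{lemma}
\label{L:Denef}
From a Diophantine system $\calP$ one can compute a Diophantine system $\calP^*$, in additional unknowns, such that
\begin{enumerate}[\upshape (a)]
\item every solution of $\calP$ in $\Z$ extends to a solution of $\calP^*$ in $\Z$;
\item every solution of $\calP^*$ in an imaginary quadratic order restricts to a solution of $\calP$ in~$\Z$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each unknown $z$ of $\calP$, adjoin new unknowns $x,y,x',y',a,b,c,d$ and the equations
\begin{gather*}
	x^2-3y^2=1, \qquad x'^2-3y'^2=1, \\
	y=5(2z^2+1)a, \qquad y'=y(2z+1+by), \qquad cy=(2d+1)(3d+1).
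\end{gather*}

(a) Let $z \in \Z$. Choose a positive power $x+y\sqrt3$ of $2+\sqrt3$ that is $1$ modulo $5(2z^2+1)$, and let $x'+y'\sqrt3=(x+y\sqrt3)^{2z+1}$. Since $x^2 \equiv 1 \pmod{y}$, the binomial theorem gives $y' \equiv (2z+1)y \pmod{y^2}$ for $z \ge 0$, and conjugation gives the same for $z<0$. This provides $a$ and $b$. Since $y \ne 0$, the Chinese remainder theorem provides $c$ and $d$.

(b) View the order inside $\CC$; its nonzero elements have absolute value at least $1$. Let $\alpha=x+y\sqrt3$. The number
\[
	\alpha/\bar\alpha = (x+y\sqrt3)(\bar x-\bar y\sqrt3) = (|x|^2-3|y|^2)+\sqrt3\,(y\bar x-x\bar y)
\]
has absolute value $1$. The last summand is purely imaginary, and has absolute value at least $\sqrt3$ unless it is $0$. Hence $\alpha=\pm\bar\alpha$. Since $\sqrt3$ is not in the quadratic field, $x$ and $y$ are both real or both purely imaginary. In the second case $x=x_0\sqrt{-D}$ and $y=y_0\sqrt{-D}$ for integers $x_0$, $y_0$, and $D>0$, and $D(3y_0^2-x_0^2)=1$. This forces $D=1$ and is then impossible modulo $3$. Thus $y \in \Z$, and similarly $y' \in \Z$.

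The last equation shows that $y \ne 0$, so $2z+1+by$ is real. That is, $2(z-\bar z)=y(\bar b-b)$. If $z \ne \bar z$, then $|z| \ge 1$ and
\[
	4|z| \ge |y| \ge 5|2z^2+1| \ge 5|z|,
\]
which is absurd. So $z \in \Z$.
\end{proof}

\section{Fano varieties attached to a system of quadratic forms}
\label{S:Fano}

Let $k$ be a field of characteristic not $2$, and let $\tau \in k^\times$. Let $q=(q_1,\ldots,q_r)$ be a system of quadratic forms in $m \ge 5$ variables, whose coefficients are polynomials in $k[t_1,t_2]$ of degree at most $e$. Let $d=e+18$. Choose an integer $N$ with
\begin{equation}
\label{E:N}
	N > r+m+2 \qquad \textup{and} \qquad 2N+5 > rd.
\end{equation}

Let $n=2N+4$, and give $\Aff^n \subset \PP^n$ the coordinates $t_1,t_2,z_1,\ldots,z_N,y_1,\ldots,y_{N+2}$. Set $z_{N+1} \colonequals t_1z_1$ and $z_{N+2} \colonequals t_2z_1$, and define
\[
	g_i \colonequals y_i^2+z_i^4-1 \qquad (1 \le i \le N+2).
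\]
Choose distinct monomials $s_1,\ldots,s_{N+2}$ of the form $z_az_b$ with $1 \le a<b \le N$.

Let $\PP^M$ be the projective space of $m \times (N+1)$ matrices $w$, with columns $w_0,\ldots,w_N$. Define a system $f=(f_1,\ldots,f_r)$ by
\begin{equation}
\label{E:f}
	f \colonequals \left( \sum_{i=1}^{N+2} s_ig_i^2-\tau^2z_1 \right) q(w_0) + \sum_{j=1}^N z_j\,q(w_j).
\end{equation}
Each $f_h$ has degree at most $d$ on $\Aff^n$, and we homogenize it to a form of bidegree $(d,2)$ on $\PP^n \times \PP^M$.

Let $\calG$ be the space of forms of bidegree $(d,2)$ having as a basis the products of a monomial of degree $d$ and a $2 \times 2$ minor of $w$. The \defi{coefficients} of an element of $\calG$ are its coordinates in this basis. For $G=(G_1,\ldots,G_r) \in \calG^r$, define
\[
	X_G \colonequals \{f+\tau^3G=0\} \subset \PP^n \times \PP^M.
\]
Call $G$ \defi{good} if $X_G$ is smooth of pure codimension $r$.

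\begin{proposition}
\label{P:smooth}
Every $G$ in some dense Zariski open subset of $\calG^r$ is good. If $G$ is good, then $X_G$ is a Fano variety.
\end{proposition}

\begin{proof}
We may assume that $k$ is algebraically closed. Let $D=n+M$. For a point $\theta=(b,w)$ of $\PP^n \times \PP^M$, let $\Sigma_\theta \subseteq \calG^r$ be the set of $G$ such that the $r$ equations vanish at $\theta$ and have linearly dependent differentials there. We divide $\PP^n \times \PP^M$ into three strata, on which $w$ has rank $1$, rank $2$, and rank at least $3$. For the first claim, it suffices to show that the codimension of $\Sigma_\theta$ always exceeds the dimension of the stratum containing $\theta$.

We will use the following count. If $r$ vectors range independently over affine subspaces of dimension $a \ge r$ in a vector space, then the dependent tuples have codimension at least $a-r+1$. Indeed, in a dependent tuple, some vector lies in the span of at most $r-1$ others.

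Suppose that $w$ has rank $1$. The matrices of rank $1$ form a Segre variety, which is smooth of codimension $(m-1)N$, and whose ideal is generated by the $2 \times 2$ minors. So the elements of $\calG$ vanish at $\theta$, and their differentials fill a space of dimension $(m-1)N$. Thus $\Sigma_\theta$ is empty or has codimension at least $(m-1)N-r+1$. The stratum has dimension $n+(m-1)+N=3N+m+3$, which is smaller by \eqref{E:N}, since $m \ge 5$.

Suppose instead that $w$ has rank at least $2$. Then $\calG$ defines a morphism to projective space near $\theta$. Let $c$ be the dimension of the kernel of its differential at $\theta$. The monomials of degree $d$ embed $\PP^n$, so $c$ is also the dimension of the corresponding kernel for the map $w \mapsto \bigwedge^2 w$ on $\PP^M$. Since $2 \ne 0$ in $k$, that kernel is identified with the space of matrices $\dot w$ such that
\begin{equation}
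\label{E:kernel}
	\dot w\xi \wedge w\xi' + w\xi \wedge \dot w\xi' = 0 \qquad \textup{for all } \xi,\xi' \in k^{N+1}.
\end{equation}
Let $I$ be the image of $w$. Taking $\xi \in \ker w$ in \eqref{E:kernel} shows that $\dot w$ kills $\ker w$. Taking $w\xi$ and $w\xi'$ independent, and wedging with $w\xi$, shows that $\dot w$ has image in $I$. Hence $\dot w=\phi w$ for some $\phi \in \End I$ whose action on $\bigwedge^2 I$ as a derivation is zero. If $\dim I=2$, this says that $\phi$ has trace $0$, so $c=3$. If $\dim I \ge 3$, it says that the matrix of $\phi$ is diagonal with $\phi_{ii}+\phi_{jj}=0$ for all $i \ne j$, so $c=0$.

The vanishing of $f_h+\tau^3G_h$ at $\theta$ is one affine linear condition on $G_h$. Subject to it, the differential ranges over an affine space of dimension $D-c$. So $\Sigma_\theta$ has codimension at least
\[
	r+(D-c-r+1)=D+1-c.
\]
This exceeds $D$ if the rank is at least $3$. If the rank is $2$, it equals $D-2$, which exceeds the dimension $D-(m-2)(N-1)$ of the stratum. This proves the first claim.

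If $G$ is good, then $X_G$ is connected, because it is a positive-dimensional complete intersection of ample divisors. By adjunction, its anticanonical bundle is the restriction of
\[
	\calO\bigl(2N+5-rd,\; m(N+1)-2r\bigr),
\]
which is ample by \eqref{E:N}.
\end{proof}

The next proposition uses the classical projection of an intersection of quadrics from a linear space contained in it.

\begin{proposition}
\label{P:rational}
If $G$ is good and $q$ is isotropic over $k(t_1,t_2)$, then $X_G$ is rational.
\end{proposition}

\begin{proof}
Let $K=k(\PP^n)$, which contains $k(t_1,t_2)$. Since $M \ge r$, the projection $X_G \to \PP^n$ is surjective. Its generic fiber $Y \subset \PP^M_K$ is integral and regular of codimension $r$, and it suffices to prove that $Y$ is rational over $K$. Let $Q \colon K^{M+1} \to K^r$ be the quadratic map defining $Y$, and let $B(a,y)=Q(a+y)-Q(a)-Q(y)$. A regular scheme of finite type over $K$ is smooth at each $K$-point, so $B(a,-)$ is surjective for every nonzero $a \in K^{M+1}$ with $Q(a)=0$.

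Choose a nonzero $x \in K^m$ with $q(x)=0$. Let $\Lambda \subset K^{M+1}$ be the $(N+1)$-dimensional space of matrices all of whose columns are multiples of $x$. Both $f$ and $G$ vanish on $\Lambda$, so $Q$ does too. For $y \in K^{M+1}$, let $B_y \colon \Lambda \to K^r$ be the linear map $a \mapsto B(a,y)$. It depends only on $y$ modulo $\Lambda$.

We claim that some $B_y$ is surjective. Choose $y_0$ with $B_{y_0}$ of maximal rank. Since $N+1>r$, there is a nonzero $a \in \ker B_{y_0}$. If $B_{y_0}$ is not surjective, then there is a $y$ with $B(a,y)$ outside its image. But then $B_{y_0+\epsilon y}$ has larger rank for all but finitely many $\epsilon \in K$, a contradiction.

Let $\Lambda'$ be a complement to $\Lambda$. For $a \in \Lambda$ and $y \in \Lambda'$, the equations $Q(a+y)=0$ read $B_y(a)=-Q(y)$. Hence, above the dense open subset of $\PP(\Lambda')$ on which $B_y$ is surjective, projection from $\PP(\Lambda)$ makes $Y-\PP(\Lambda)$ a Zariski locally trivial bundle of affine spaces. Thus $Y$ has a nonempty open subscheme that is rational.
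\end{proof}

\section{Rational curves over valued fields}
\label{S:valued}

Keep the notation of Section~\ref{S:Fano}. Assume now that $k$ is algebraically closed and has a valuation $v \colon k^\times \to \Q$ with $v(\tau)=1$. Let $\calO$ be the valuation ring. Its residue field $\kappa$ is algebraically closed; assume that $\Char \kappa \ne 2$.

\begin{proposition}
\label{P:irrational}
Suppose that $q$ is defined over $\calO[t_1,t_2]$, and that its reduction $\bar q$ is anisotropic over $\kappa(t_1,t_2)$. If $G$ is good and has coefficients in $\calO$, then $X_G$ is not retract rational.
\end{proposition}

Before the proof, we introduce two fields. Let
\[
	L \colonequals \kappa(t_1,t_2,z_1,\ldots,z_N)[y_1,\ldots,y_{N+2}]/(g_1,\ldots,g_{N+2}).
\]
Since $\kappa(t_1,t_2,z_1,\ldots,z_N)=\kappa(z_1,\ldots,z_{N+2})$, this is the function field of $C^{N+2}$, where $C$ is the genus~$1$ curve $y^2=1-z^4$. Let $\bar\eta \in \Aff^n(L)$ be the point whose coordinates are the classes of the coordinate functions.

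Define a field $F_0$ and a point $\eta \in \Aff^n(F_0)$ in the same way, with $k$ in place of $\kappa$. The Gauss valuation on $k(t_1,t_2,z_1,\ldots,z_N)$ extends to a valuation $v$ on $F_0$ with residue field $L$ and value group $\Q$. The point $\eta$ is integral, with reduction $\bar\eta$. Let $F$ be the completion of $F_0$.

\begin{lemma}
\label{L:residue}
Let $u$ be an indeterminate.
\begin{enumerate}[\upshape (a)]
\item If $\bar q$ is anisotropic over $\kappa(t_1,t_2)$, then the system
\[
	\sum_{i=1}^{N+2} s_i\,\bar q(x'_i) + \sum_{j=1}^N z_j\,\bar q(x_j),
\]
in independent vectors $x'_i$ and $x_j$, is anisotropic over $L(u)$.
\item Suppose that $\bar b \in \Aff^n(L(u))$ satisfies $g_i(\bar b)=0$ for all $i$, and is regular at $u=0$ with value $\bar\eta$. Then $\bar b=\bar\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For each $i \le N+2$, the element $1-z_i^4$ is a square in $\kappa(t_1,t_2)[[z_1,\ldots,z_N]]$. So $L(u)$ embeds in $\kappa(t_1,t_2)((z_1))\cdots((z_N))((u))$. The $s_i$ and the $z_j$ in the sum are distinct squarefree monomials in $z_1,\ldots,z_N$. Now apply Lemma~\ref{L:Springer} repeatedly.

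(b) Each $(z_i(\bar b),y_i(\bar b))$ is an $L(u)$-point of $C$. It is constant, because $C$ has genus $1$. In particular, $z_1(\bar b)=z_1(\bar\eta) \ne 0$. Hence $t_1(\bar b)=z_{N+1}(\bar b)/z_1(\bar b)$ and $t_2(\bar b)=z_{N+2}(\bar b)/z_1(\bar b)$ are constant too.
\end{proof}

For $\rho \in \R$, let $v_\rho$ be the valuation on the rational function field $F(\zeta)$ given on polynomials by
\[
	v_\rho\Bigl(\sum_j a_j\zeta^j\Bigr) \colonequals \min_j\,\bigl(v(a_j)+j\rho\bigr).
\]
The following facts about $\varphi \in F(\zeta)^\times$ can be read off from this formula.
\begin{itemize}
\item The function $\rho \mapsto v_\rho(\varphi)$ is continuous and piecewise linear, with finitely many pieces, each having rational slope and intercept.
\item If $\varphi$ is regular at $0$, then $v_\rho(\varphi) \to v(\varphi(0))$ as $\rho \to +\infty$. If $\varphi$ is regular and nonzero at $\infty$, then $v_\rho(\varphi)=v(\varphi(\infty))$ for $\rho \ll 0$.
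\item If $\rho \in \Q$, then the residue field of $v_\rho$ is $L(u)$, where $u$ is the class of $\zeta/a$ for some $a \in k$ with $v(a)=\rho$. If moreover $v_\rho(\varphi)=0$, then the slope just to the right of $\rho$ is the order at $u=0$ of the reduction of $\varphi$.
\end{itemize}
The valuation of a vector means the minimum of the valuations of its entries.

\begin{proof}[Proof of Proposition~\ref{P:irrational}]
Let $X=X_G$. Suppose that $X$ is retract rational, and choose $X'$, $W$, $\iota$, $\pi$ as in Section~\ref{S:varieties}, with $X'$ lying above $\Aff^n$.

For any nonzero $x \in k^m$, the matrix with columns $x,\tau x,0,\ldots,0$ defines an $F$-point of $X$ above $\eta$. Indeed, $G$ vanishes there because the matrix has rank $1$, and $f$ vanishes there because $g_i(\eta)=0$ for all $i$. Since $X$ is smooth and $F$ is complete, the implicit function theorem shows that every neighborhood of this point in $X(F)$ is Zariski dense in $X_F$. So there exists $\theta_0 \in X'(F)$ whose image in $\Aff^n(F)$ is integral with reduction $\bar\eta$. Choose also $\theta_\infty \in X'(k)$. Then
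\[
	\zeta \longmapsto \pi\left( \frac{\iota(\theta_0)+\zeta\,\iota(\theta_\infty)}{1+\zeta} \right)
\]
is a rational map $\PP^1_F \dashrightarrow X'_F$ that is defined at $0$ and $\infty$, with values $\theta_0$ and $\theta_\infty$. Write it as $(b,w)$, where $b \in \Aff^n(F(\zeta))$ and $w$ is a nonzero matrix over $F(\zeta)$. Define
\[
	\mu(\rho) \colonequals v_\rho(b-\eta), \qquad \gamma(\rho) \colonequals \min_i v_\rho(g_i(b)),
\]
with $\gamma=+\infty$ if all the $g_i(b)$ are $0$.

By the choice of $\theta_0$, we have $\mu(\rho)>0$ for $\rho \gg 0$. At $\zeta=\infty$, the first coordinate of $b-\eta$ has the form $a-t_1$ with $a \in k$, and $v(a-t_1) \le 0$. So $\mu(\rho) \le 0$ for $\rho \ll 0$. Let $\rho_0$ be the largest zero of $\mu$. Then $\mu(\rho)>0$ for all $\rho>\rho_0$. In particular, the slope of $\mu$ just to the right of $\rho_0$ is nonzero, so $\rho_0 \in \Q$.

We claim that $\gamma(\rho) \ge 1$ for every rational $\rho>\rho_0$. For such a $\rho$, the point $b$ is $v_\rho$-integral with reduction $\bar\eta$, so $\gamma(\rho)>0$. Suppose that $\gamma(\rho)<1$. Define
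\[
	x'_i \colonequals g_i(b)\,w_0 \quad (1 \le i \le N+2), \qquad x_j \colonequals w_j \quad (1 \le j \le N).
\]
These vectors are not all zero. Scale $w$ so that the minimum of their valuations is $0$. Then $v_\rho(w) \ge -\gamma(\rho)$. With all coefficients evaluated at $b$, the equations of $X$ say that
\[
	\sum_{i=1}^{N+2} s_i\,q(x'_i) + \sum_{j=1}^N z_j\,q(x_j) = \tau^2z_1\,q(w_0)-\tau^3G(w).
\]
The right side has valuation at least $2-2\gamma(\rho)>0$. Reduction therefore gives a nontrivial zero over $L(u)$ of the system in Lemma~\ref{L:residue}(a). This contradiction proves the claim.

By continuity, $\gamma(\rho_0) \ge 1$. Since $\mu(\rho_0)=0$, the point $b$ is $v_{\rho_0}$-integral, and its reduction $\bar b \in \Aff^n(L(u))$ is different from $\bar\eta$. Since $\gamma(\rho_0)>0$, we have $g_i(\bar b)=0$ for all $i$. Finally, each coordinate of $b-\eta$ has positive valuation for all $\rho>\rho_0$, so its reduction at $\rho_0$ is either identically zero or of positive order at $u=0$. Thus $\bar b$ is regular at $u=0$ with value $\bar\eta$. Lemma~\ref{L:residue}(b) now gives $\bar b=\bar\eta$, a contradiction.
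\end{proof}

\begin{remark}
\label{R:valuations}
A $\Q$-valued valuation on a field extends to a $\Q$-valued valuation on any larger field. To see this, take the Gauss extension with respect to a transcendence basis, and then extend to the remaining algebraic extension. The elements of the chosen basis have transcendental residues.
\end{remark}

\section{Proof of Theorem~\ref{T:family}: an undecidable family}

By the Davis--Putnam--Robinson--Matiyasevich theorem \cite{Mat70}, there is an integer polynomial $H$ such that $A$ is the set of $x \in \Z$ for which $H(x,a_1,\ldots,a_s)=0$ is solvable in integers $a_1,\ldots,a_s$. Apply Lemma~\ref{L:Denef} to the equation $H=0$. Let $\calP$ be the resulting system, together with the equation $\omega^2+x^2=0$ in one more unknown $\omega$.

For a prime $\ell$, the system $\calP$ has a solution in $\Z[\ell i]$ if and only if some $x \in A$ satisfies $xi \in \Z[\ell i]$. Since $A$ consists of primes,
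\begin{equation}
\label{E:membership}
	\calP \textup{ has a solution in } \Z[\ell i] \quad \Longleftrightarrow \quad \ell \in A.
\end{equation}
Also, $\calP$ has no solution in $\Z$, because $0 \notin A$.

Let $q$ be the system attached to $\calP$ by Proposition~\ref{P:encoding}. Carry out the construction of Section~\ref{S:Fano} over $\Q(\lambda)$, with $\tau=5$. By Proposition~\ref{P:smooth}, and because $\Z$ is infinite, there is a good $G$ with coefficients in $\Z$. The equations $f+\tau^3G=0$ have coefficients in $\Z[\lambda]$. They define a family $\calX$ that is smooth of codimension $r$ over a dense open $U \subseteq \Aff^1_\Q-\{0,1\}$. Its fibers are Fano, by Proposition~\ref{P:smooth} again. Let $\lambda \in U(\CC)$.

\medskip

(a) By \eqref{E:membership} and Proposition~\ref{P:encoding}, the system $q$ is isotropic over $\CC(t_1,t_2)$. By Proposition~\ref{P:rational}, $\calX_\lambda$ is rational.

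\medskip

(b) Extend the $5$-adic valuation to $\CC$ as in Remark~\ref{R:valuations}. If $\lambda$ is transcendental, include it in the transcendence basis. Then its residue $\bar\lambda$ is transcendental over $\F_5$, so $\End E_{\bar\lambda}=\Z$.

Suppose instead that $\End E_\lambda \isom \Z[\ell i]$ with $\ell \notin A \cup \{5\}$. The $j$-invariant of $E_\lambda$ is an algebraic integer, and
\[
	2^8(\lambda^2-\lambda+1)^3=j\,\lambda^2(\lambda-1)^2.
\]
So $\lambda$ and $\lambda-1$ are units for our valuation. We now use Deuring's reduction theorem \cite[Chapter~13, Theorem~12]{Lan87}: if an elliptic curve has complex multiplication by an order of conductor prime to $p$, in a field in which $p$ splits, then good reduction at a place above $p$ preserves its endomorphism ring. Since $5$ splits in $\Q(i)$ and $\ell \ne 5$, this gives $\End E_{\bar\lambda} \isom \Z[\ell i]$.

In both cases, $\calP$ has no solution in $\End E_{\bar\lambda}$. Proposition~\ref{P:encoding}, applied over the residue field $\kappa$, shows that $\bar q$ is anisotropic over $\kappa(t_1,t_2)$. By Proposition~\ref{P:irrational}, $\calX_\lambda$ is not retract rational. \qed

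\begin{proof}[Proof of Corollary~\ref{C:undecidable}]
Take $A$ to be recursively enumerable but not decidable. Given a prime $\ell$, one can compute the ring class polynomial of discriminant $-4\ell^2$, and hence an algebraic number $\lambda_\ell$ with $\End E_{\lambda_\ell} \isom \Z[\ell i]$. The $\lambda_\ell$ are distinct, so all but finitely many lie in $U$. Thus, for all large $\ell$, each of the three properties of $\calX_{\lambda_\ell}$ is equivalent to $\ell \in A$.
\end{proof}

\begin{remark}
For this family, no computable function of $\lambda \in U(\Qbar)$ bounds the least degree of a birational parametrization of $\calX_\lambda$ when one exists. Indeed, the existence of a parametrization of a given degree can be decided by elimination theory; compare \cite{Tru18}.
\end{remark}

\section{Proof of Theorem~\ref{T:fields}}

If $\Char k=0$, let $R_0=\Z$, $\tau=5$, and $\lambda=-1$. If $\Char k=p>0$, choose $\tau \in k$ transcendental over $\F_p$, and choose $\lambda \in \overline{\F}_p-\{0,1\}$ such that $E_\lambda$ is ordinary; then let $R_0=\F[\tau]$, where $\F=\F_p(\lambda)$. Let $k_0$ be the fraction field of $R_0$. Extend the $\tau$-adic valuation of $k_0$ to $k$ as in Remark~\ref{R:valuations}, with residue field $\kappa$.

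The curve $E_\lambda$ over $k$ and its reduction over $\kappa$ have the same endomorphism ring, an imaginary quadratic order $\mathfrak{o}$. In characteristic $0$, this holds with $\mathfrak{o}=\Z[i]$ by Deuring's theorem. In characteristic $p$, it holds because both curves are base extensions of one ordinary curve over $\overline{\F}_p$.

Given $\calP$, compute the system $\calP^*$ of Lemma~\ref{L:Denef}. It has a solution in $\mathfrak{o}$ if and only if $\calP$ has a solution in $\Z$. Next compute the system $q$ attached to $\calP^*$ by Proposition~\ref{P:encoding}, specialized at $\lambda$, and the forms $f$ of \eqref{E:f}. Run through the $G$ with coefficients in $R_0$, testing each by the Jacobian criterion, until a good one appears. The search ends, by Proposition~\ref{P:smooth}, because $R_0$ is infinite. Output the smooth Fano variety $X=X_G$.

If $\calP$ has a solution in $\Z$, then $q$ is isotropic over $k(t_1,t_2)$, and $X_k$ is rational by Proposition~\ref{P:rational}. Otherwise $\bar q$ is anisotropic over $\kappa(t_1,t_2)$, and $X_k$ is not retract rational by Proposition~\ref{P:irrational}. \qed

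\begin{remark}
The proof needs a nontrivial valuation on $k$, so it says nothing about varieties over $\overline{\F}_p$. We also leave characteristic $2$ untreated.
\end{remark}

\begin{thebibliography}{KMM92}

\bibitem[CTP16]{CTP16}
J.-L. Colliot-Th\'el\`ene and A. Pirutka, \emph{Hypersurfaces quartiques de dimension 3: non-rationalit\'e stable}, Ann. Sci. \'Ec. Norm. Sup\'er. (4) \textbf{49} (2016), 371--397.

\bibitem[Den75]{Den75}
J. Denef, \emph{Hilbert's tenth problem for quadratic rings}, Proc. Amer. Math. Soc. \textbf{48} (1975), 214--220.

\bibitem[Den78]{Den78}
J. Denef, \emph{The Diophantine problem for polynomial rings and fields of rational functions}, Trans. Amer. Math. Soc. \textbf{242} (1978), 391--399.

\bibitem[Eis04]{Eis04}
K. Eisentr\"ager, \emph{Hilbert's tenth problem for function fields of varieties over $\CC$}, Int. Math. Res. Not. (2004), no.~59, 3191--3205.

\bibitem[HPT18]{HPT18}
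B. Hassett, A. Pirutka, and Yu. Tschinkel, \emph{Stable rationality of quadric surface bundles over surfaces}, Acta Math. \textbf{220} (2018), 341--365.

\bibitem[KR92]{KR92}
K. H. Kim and F. W. Roush, \emph{Diophantine undecidability of $\CC(t_1,t_2)$}, J. Algebra \textbf{150} (1992), 35--44.

\bibitem[Kol04]{Kol04}
J. Koll\'ar, \emph{Specialization of zero cycles}, Publ. Res. Inst. Math. Sci. \textbf{40} (2004), 689--708.

\bibitem[KMM92]{KMM92}
J. Koll\'ar, Y. Miyaoka, and S. Mori, \emph{Rational connectedness and boundedness of Fano manifolds}, J. Differential Geom. \textbf{36} (1992), 765--779.

\bibitem[KT19]{KT19}
M. Kontsevich and Yu. Tschinkel, \emph{Specialization of birational types}, Invent. Math. \textbf{217} (2019), 415--432.

\bibitem[Kuz10]{Kuz10}
A. Kuznetsov, \emph{Derived categories of cubic fourfolds}, Cohomological and geometric approaches to rationality problems, Progr. Math., vol.~282, Birkh\"auser, 2010, pp.~219--243.

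\bibitem[Lan87]{Lan87}
S. Lang, \emph{Elliptic functions}, 2nd ed., Graduate Texts in Mathematics, vol.~112, Springer, 1987.

\bibitem[Mat70]{Mat70}
Yu. V. Matiyasevich, \emph{The Diophantineness of enumerable sets}, Dokl. Akad. Nauk SSSR \textbf{191} (1970), 279--282.

\bibitem[MS20]{MS20}
Yu. Matiyasevich and Z.-W. Sun, \emph{On Diophantine equations over $\Z[i]$ with 52 unknowns}, preprint, 2020.

\bibitem[Poo14]{Poo14}
B. Poonen, \emph{Undecidable problems: a sampler}, Interpreting G\"odel: critical essays, Cambridge Univ. Press, 2014, pp.~211--241.

\bibitem[Sal84]{Sal84}
D. J. Saltman, \emph{Retract rational fields and cyclic Galois extensions}, Israel J. Math. \textbf{47} (1984), 165--215.

\bibitem[Sch19]{Sch19}
S. Schreieder, \emph{On the rationality problem for quadric bundles}, Duke Math. J. \textbf{168} (2019), 187--223.

\bibitem[Spr55]{Spr55}
T. A. Springer, \emph{Quadratic forms over fields with a discrete valuation. I}, Indag. Math. \textbf{17} (1955), 352--362.

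\bibitem[Tru18]{Tru18}
T. T. Truong, \emph{Bounded birationality and isomorphism problems are computable}, preprint, 2018.

\bibitem[Voi15]{Voi15}
C. Voisin, \emph{Unirational threefolds with no universal codimension 2 cycle}, Invent. Math. \textbf{201} (2015), 207--237.

\end{thebibliography}

\end{document}
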